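\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{condition}[theorem]{Condition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{A stability theorem for convolution equations, with an application to self-attracting self-avoiding walks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that diffusive behaviour of a signed renewal equation on $\Z^d$ survives small perturbations of its kernel. We apply this to the standard lattice model of polymer collapse, the nearest-neighbour self-avoiding walk with a reward for each contact. In every dimension $d\ge5$, and for every sufficiently weak finite-range interaction of either sign, the partition function grows purely exponentially, the mean-square displacement is linear, and the path converges to Brownian motion. Earlier results with attraction in these dimensions required spread-out steps.
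\end{abstract}

\section{Introduction}

\subsection{On signed renewal equations}

Given a sequence $\bP=\{P_m\}_{m\ge1}$ of finitely supported real functions on $\Z^d$, put
\begin{equation}\label{conv}
A_0=\delta_0,\qquad A_n=\sum_{m=1}^nP_m*A_{n-m}\quad(n\ge1).
\end{equation}
The masses $a_n=\sum_xA_n(x)$ and $p_m=\sum_xP_m(x)$ then satisfy
\begin{equation}\label{mass}
a_0=1,\qquad a_n=\sum_{m=1}^np_ma_{n-m}.
\end{equation}
For a nonnegative kernel, this describes a random walk that jumps at renewal times. Lace expansions produce kernels of both signs, and then even the boundedness of $a_n$ is in question.

Avena, Bolthausen and Ritzmann \cite{ABR} solve such equations in real space, when the kernel is close to a single Gaussian step. They first obtain the increments of $a_n$ as the fixed point of a contraction. They then insert a Gaussian of mass $a_n$ into the equation, and tune its variance so that the second-order part of the defect cancels.

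We use this idea with a different base point. Our kernel is close to that of an interacting model already known to be diffusive, which may be far from any random walk. Taking the self-avoiding walk as that model, we can switch on an attraction between its monomers.

\subsection{Main result on convolution equations}

We write $|x|$ for the Euclidean norm, and $\phi_t$ for the centred normal law on $\mathbb R^d$ with covariance $t$ times the identity, so that $\phi_0=\delta_0$. A function on $\Z^d$ is \emph{symmetric} if it is invariant under permutations and sign changes of the coordinates. Set
\[
\bar p_m=\sum_x|x|^2P_m(x),\qquad \|\bP\|=\sum_{m\ge1}\sum_x(m+|x|^2)\,|P_m(x)|.
\]

\begin{condition}[Assumptions on the kernel]\label{cond}\leavevmode
\begin{enumerate}
\item[P1] Each $P_m$ is symmetric and vanishes for $|x|>m$.
\item[P2] $\|\bP\|<\infty$ and $\sum_mp_m=1$.
\item[P3] The solution of \eqref{conv} is nonnegative.
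\end{enumerate}
\end{condition}

\begin{theorem}[Stability of diffusive behaviour]\label{thm:conv}
Let $\bP^0$ satisfy Condition \ref{cond}, and suppose that $a_n^0$ and $n^{-1}\sum_x|x|^2A^0_n(x)$ have positive finite limits. There exist $\eta>0$ and $C<\infty$ such that the following holds for every $\bP$ satisfying Condition \ref{cond} and $\|\bP-\bP^0\|\le\eta$. The numbers
\begin{equation}\label{consts}
\alpha=\Big(\sum_mmp_m\Big)^{-1},\qquad \sigma^2=\frac{\alpha}{d}\sum_m\bar p_m
\end{equation}
are positive, and:
\begin{enumerate}
\item[a)] $a_n\to\alpha$ and $\sup_na_n\le C$;
\item[b)] $\sum_x|x|^2A_n(x)\sim\alpha d\sigma^2n$;
\item[c)] $\sum_xf(x/\sqrt n)A_n(x)\to\alpha\int f\,d\phi_{\sigma^2}$ for every bounded continuous $f$.
\end{enumerate}
\end{theorem}

\subsection{The interacting self-avoiding walk and result}

Fix an integer $\rho\ge1$. A \emph{potential} is a symmetric function $v:\Z^d\setminus\{0\}\to\mathbb R$ that vanishes for $|x|_\infty>\rho$. Its strength is $\kappa=\max|v|$. Let $\Omega_n$ be the set of $n$-step nearest-neighbour walks starting at $0$. For a walk $\gamma$, put
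\[
U_{st}=\begin{cases}-1&\text{if }\gamma_s=\gamma_t,\\ e^{v(\gamma_t-\gamma_s)}-1&\text{otherwise,}\end{cases}
\qquad K[a,b]=\prod_{a\le s<t\le b}(1+U_{st}),
\]
and define
\[
C_n(x)=\sum_{\gamma\in\Omega_n:\,\gamma_n=x}K[0,n],\qquad c_n=\sum_xC_n(x),\qquad \mathbb P_n(\gamma)=\frac{K[0,n]}{c_n}.
\]
For $v=0$, the measure $\mathbb P_n$ is uniform on self-avoiding walks. For $v(x)=\beta\one\{|x|=1\}$ with $\beta>0$, a self-avoiding walk has probability proportional to
\[
\exp\big(\beta\,\#\{s<t-1:\ |\gamma_s-\gamma_t|=1\}\big).
\]
This is the usual model of a polymer in a poor solvent. It is expected to behave like the self-avoiding walk up to a positive value of $\beta$, the theta point, and to collapse beyond it. We prove that such an extended phase exists above four dimensions.

\begin{theorem}[The extended phase]\label{thm:saw}
For $d\ge5$ and $\rho\ge1$ there exists $\kappa_0(d,\rho)>0$ with the following property. For every potential with $\kappa\le\kappa_0$ there are $\mu_v,\alpha,\sigma\in(0,\infty)$ such that, as $n\to\infty$:
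\begin{enumerate}
\item[a)] $c_n\sim\alpha\mu_v^n$;
\item[b)] $\mathbb E_n|\gamma_n|^2\sim d\sigma^2n$;
\item[c)] under $\mathbb P_n$, the process $\big(\gamma_{\lfloor nt\rfloor}/(\sigma\sqrt n)\big)_{0\le t\le1}$ converges in law, in the Skorokhod topology, to standard Brownian motion.
\end{enumerate}
\end{theorem}

\begin{remark}\leavevmode
\begin{enumerate}
\item[a)] The steps are nearest-neighbour, self-avoidance is strict, and $v$ may change sign.
\item[b)] The proof also gives the bubble condition and the infrared bound at the critical point, and the continuity of $\mu_v,\alpha,\sigma$ at $v=0$.
\item[c)] The restriction $d\ge5$ should be sharp, since diffusivity is predicted to fail in lower dimensions already for $v=0$.
\item[d)] For $v=0$ we quote the computer-assisted theorem of Hara and Slade (Theorem \ref{thm:HS}). No further numerical estimate is needed. Our $\kappa_0$ comes from a compactness argument, and we do not locate the theta point.
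\end{enumerate}
\end{remark}

\subsection{Related literature and structure of the paper}

The lace expansion is due to Brydges and Spencer \cite{BS}. Hara and Slade \cite{HS1,HS2} used it to prove Theorem \ref{thm:saw} for $v=0$. The usual estimates rely on $1+U_{st}\le1$, which allows one to cut a walk and discard the interaction between the parts. Any attraction destroys this inequality. See \cite[Chapter 6]{dH} for the conjectured phase diagram of polymer collapse and the associated open problems.

Ueltschi \cite{Ue} observed that the entropy lost through self-avoidance can pay for a weak attraction. He proved diffusivity in $d\ge5$ for spread-out, slowly varying step distributions of infinite range. Hammond and Helmuth \cite{HH} treated bounded steps, with a reward for adjacent parallel edges. They obtained an averaged form of submultiplicativity by flipping edges, and deduced mean-field decay of the critical two-point function for spread-out steps in $d\ge5$. Bauerschmidt, Slade and Wallace \cite{BSW} studied a continuous-time weakly self-avoiding walk with attraction in $d=4$, by renormalisation. We know of no earlier proof of diffusivity for the nearest-neighbour contact model in any dimension $d\ge2$.

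Our proof of Theorem \ref{thm:saw} has three steps.
\begin{enumerate}
\item[1)] Show that the past of the walk repels its future on average, as long as the two-point function is bounded.
\item[2)] Deduce that the critical lace kernel is close in norm to the one for $v=0$.
\item[3)] Apply Theorem \ref{thm:conv}, and pass from the endpoint to the path.
\end{enumerate}
Step 1 is the main new ingredient. Its goal is that of \cite{Ue,HH}, but a local flip may be blocked by the walk itself. We instead erase everything between the first and last visits to a box, as in Kesten's pattern theorem \cite{Ke}. The erased part can be arbitrarily long, and we bound its weight by the very inequality being proved. Step 2 uses the standard diagrams and Slade's continuity argument \cite{Sl}; here, unlike \cite{ABR}, we use Fourier transforms. The passage to the path follows \cite[Section 6.6]{MS}, once a fixed-length version of Step 1 is available.

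Section \ref{sec:conv} proves Theorem \ref{thm:conv}, and Section \ref{sec:saw} carries out the three steps.

\section{Proof of the stability theorem for convolution equations}\label{sec:conv}

We treat the masses first. We then prove the theorem assuming Lemma \ref{lem:defect}, whose proof closes the section.

\subsection{On the masses}

Put $q_0=1$, $q_n=a_n-a_{n-1}$ for $n\ge1$, and $\tau_n=\sum_{m>n}p_m$ for $n\ge0$. We use the same letter for a sequence and its generating function. By \eqref{mass} and P2,
\[
(1-p(s))\,a(s)=1,\qquad 1-p(s)=(1-s)\tau(s).
\]
Thus $\tau*q=\delta_0$. Since $\tau_0=1$, this equation determines $q$.

\begin{proposition}\label{prop:mass}
We have $q^0\in\ell^1$. If $\|\bP-\bP^0\|\le(2\|q^0\|_1)^{-1}$, then $\|q\|_1\le2\|q^0\|_1$, and Theorem \ref{thm:conv} a) holds with $\alpha>0$.
\end{proposition}

\begin{proof}
The sequence $\tau^0$ is summable. We claim that $\tau^0(s)\ne0$ for $|s|\le1$. For $|s|<1$ this follows from $\tau^0(s)q^0(s)=1$. Abel's theorem gives $\tau^0(1)=1/\lim a_n^0\ne0$.

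Suppose that $\tau^0(s)=0$ with $|s|=1$ and $s\ne1$. Since $p^0$ is Lipschitz on the closed disc, $|1-p^0(rs)|=O(1-r)$ as $r\uparrow1$. Since $a_n^0$ converges, $(1-r)a^0(rs)\to0$. This contradicts $(1-p^0)a^0=1$, and proves the claim. Wiener's lemma now gives $q^0\in\ell^1$.

Next, $\|\tau-\tau^0\|_1\le\|\bP-\bP^0\|$. Hence
\[
\Psi(g)=q^0+q^0*(\tau^0-\tau)*g
\]
is a contraction of $\ell^1(\mathbb N_0)$ with constant $1/2$. Its fixed point has norm at most $2\|q^0\|_1$. Convolving $g=\Psi(g)$ with $\tau^0$ gives $\tau*g=\delta_0$, so the fixed point is $q$. Therefore $a_n\le2\|q^0\|_1$ and $a_n\to\sum q_n=1/\sum\tau_n=\alpha$. This limit is nonzero, and it is nonnegative by P3.
\end{proof}

\subsection{Proof of Theorem \ref{thm:conv}}

Let $b_n=\sum_x|x|^2A_n(x)$. By symmetry, \eqref{conv} gives $b=p*b+\bar p*a$, and so $b=a*\bar p*a$. Consequently $b_n/n\to\alpha^2\sum_m\bar p_m$. Applied to $\bP^0$, this shows that $\sum_m\bar p^0_m>0$. For small $\eta$ we thus have $\sigma^2>0$, and b) follows.

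For c), we compare $A_n$ with $E_n=a_n\phi_{n\sigma^2}$, as in \cite{ABR}. By \eqref{mass}, the defect of this sequence in \eqref{conv} is
\[
\Delta_j=E_j-\sum_{m=1}^jP_m*E_{j-m}=\sum_{m=1}^ja_{j-m}\,\phi_{(j-m)\sigma^2}*(p_m\phi_{m\sigma^2}-P_m).
\]
Induction on $n$ gives
\begin{equation}\label{duhamel}
E_n-A_n=\sum_{j=1}^nA_{n-j}*\Delta_j.
\end{equation}

\begin{lemma}\label{lem:defect}
Let $f$ and its derivatives up to order four be bounded, and put $f_n=f(\cdot/\sqrt n)$. Then $\sum_{j=1}^n\|\Delta_j*f_n\|_\infty\to0$.
\end{lemma}

By P3 and a), $\|A_n\|_1=a_n\le C$. So \eqref{duhamel} and the lemma give c) for smooth $f$. The measures involved are nonnegative, and weak convergence follows. \qed

\subsection{Proof of Lemma \ref{lem:defect}}

Put $w_m=\sum_x(m+|x|^2)|P_m(x)|$ and $r_m=\frac12(m\sigma^2p_m-\bar p_m/d)$. Then $|r_m|=O(w_m)$, and the choice \eqref{consts} makes $\sum_mr_m=0$. Write $\nabla^2$ for the Laplacian. Taylor's formula and P1 give
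\[
\big\|(p_m\phi_{m\sigma^2}-P_m)*f_n-r_m\nabla^2f_n\big\|_\infty\le C_f\,n^{-1}w_m\min(1,m/\sqrt n).
\]
By the heat equation,
\[
\big\|(\phi_{(j-m)\sigma^2}-\phi_{j\sigma^2})*\nabla^2f_n\big\|_\infty\le C_f\,n^{-1}\min(1,m/n).
\]
Hence, with a larger $C_f$,
\[
n\|\Delta_j*f_n\|_\infty\le C_f\Big|\sum_{m\le j}a_{j-m}r_m\Big|+C_f\sum_mw_m\min(1,m/\sqrt n).
\]
By dominated convergence, the first term tends to $0$ as $j\to\infty$, and the second as $n\to\infty$. Averaging over $j\le n$ completes the proof. \qed

\section{Application to self-attracting walks: Proof of Theorem \ref{thm:saw}}\label{sec:saw}

From now on $d\ge5$. The letter $L$ denotes constants that depend only on $d$ and $\rho$, and ``small $\kappa$'' also refers only to $d$ and $\rho$. A superscript $0$ indicates $v=0$, and $\mu\in[d,2d-1]$ is the connective constant. Let
\[
G_z(x)=\sum_nz^nC_n(x),\qquad H_z=G_z-\delta_0,\qquad \chi(z)=\sum_xG_z(x),
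\]
and let $z_c=z_c(v)$ be the radius of convergence of $\chi$. Each vertex of a self-avoiding walk interacts with at most $(2\rho+1)^d$ others, so
\[
e^{-L\kappa n}C_n^0\le C_n\le e^{L\kappa n}C_n^0.
\]
Thus $z_c\to1/\mu$ as $\kappa\to0$. With $z_0=1/(4d)$, we have $2z_0\le z_c<1$ for small $\kappa$. Fourier variables $k$ range over $[-\pi,\pi]^d$, with normalised Lebesgue measure.

We use the following published facts. The first is \cite[Theorem 1.1]{HS1}. The others belong to the convergence estimates of \cite[Section 2]{HS1} and \cite{HS2}; for the infrared bound see also \cite[Section 3]{Liu}.

\begin{theorem}[Hara and Slade]\label{thm:HS}
Let $d\ge5$ and $v=0$. Then $c_n^0\mu^{-n}$ and $n^{-1}\mathbb E^0_n|\gamma_n|^2$ have positive finite limits. There are constants $B_0$ and $\Theta_0$, with $B_0(1+B_0)<1$, such that for all $0\le z<1/\mu$,
\[
\|H_z^0\|_2^2\le B_0,\qquad \sup_k|k|^2|\hat G^0_z(k)|\le\Theta_0,\qquad \sup_x|x|^2G^0_z(x)\le\Theta_0.
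\]
\end{theorem}

We fix $B_1>B_0$ with $B_1(1+B_1)<1$.

\subsection{The lace functions and the recursion}

The identities recalled here are algebraic, and hold for any real $U_{st}$; see \cite[Section 5.2]{MS} or \cite[Section 3.1]{ABR}. A graph on $[a,b]$ is a set of pairs $st$ of integers with $a\le s<t\le b$. It is connected if $a$ and $b$ belong to pairs, and every integer between them lies strictly inside a pair. Let $J[a,b]$ be the sum of $\prod_{st}U_{st}$ over connected graphs. Then
\begin{align}
K[0,n]&=K[1,n]+\sum_{m=1}^nJ[0,m]K[m,n],\label{KJ}\\
K[0,n]&=K[0,t]K[t,n]+\sum_{a<t<b}K[0,a]J[a,b]K[b,n]\qquad(0<t<n).\label{KJK}
\end{align}
Define $\Pi_m(x)$ and $\overline\Pi_m(x)$ as the sums of $J[0,m]$ and of $|J[0,m]|$ over $\gamma\in\Omega_m$ with $\gamma_m=x$. By \eqref{KJ}, $A_n=z^nC_n$ solves \eqref{conv} with the kernel
\[
P^{v,z}_m(x)=z^m\big(\Pi_m(x)+\one\{m=1,\,|x|=1\}\big).
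\]
This kernel satisfies P1 and P3.

A lace on $[0,m]$ is either the single pair $0m$, or a graph $\{s_1t_1,\dots,s_Nt_N\}$ with $N\ge2$ and
\[
0=s_1<s_2<t_1\le s_3<t_2\le\dots\le s_N<t_{N-1}<t_N=m.
\]
With $t_0=1$, a pair $st$ is \emph{compatible} with the lace in the following three cases:
\begin{equation}\label{compat}
t<t_1;\qquad t_i<t<t_{i+1}\text{ and }s\ge t_{i-1};\qquad t=t_i\text{ and }s>s_i.
\end{equation}
Resummation gives
\begin{equation}\label{lace}
J[0,m]=\sum_{\text{laces}}\ \prod_{i=1}^NU_{s_it_i}\prod_{st\text{ compatible}}(1+U_{st}).
\end{equation}

\subsection{Repulsion on average}

For a walk $\omega$ with any starting point and $|\omega|$ steps, put $W_z(\omega)=z^{|\omega|}K[0,|\omega|]$. Only self-avoiding walks have nonzero weight. We identify such a walk with its set of vertices, and write $\omega^\circ$ for this set without the two endpoints. For a set $S$, let
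\[
I(\omega,S)=\#\{(x,y)\in\omega\times S:\ |x-y|_\infty\le\rho\}.
\]

We dominate the influence of the past by a class of environments that is closed under adding more past. Tile $\Z^d$ by cubes of side $\rho+1$, called \emph{cells}. For a cell $Q$, let $Q^+$ and $Q^{++}$ be the concentric cubes made of $3^d$ and $5^d$ cells. An \emph{obstacle set} is a set $O$ with at most one point in each cell. Let $N_O(S)$ be the number of cells $Q$ such that $Q$ meets $O$ and $Q^+$ meets $S$. Define
\[
W_z^O(\omega)=W_z(\omega)\,\one\{\omega^\circ\cap O=\emptyset\}\,e^{\lambda N_O(\omega)},\qquad \lambda=3\kappa(\rho+1)^d(2\rho+1)^d.
\]
So each obstacle forbids one site, and pays the walk once for coming close to it.

Let $O\vee S$ be an obstacle set that contains one point of $O\cup S$ in each cell meeting $O\cup S$, chosen by a fixed rule. Then
\begin{equation}\label{closed}
\lambda N_O(S\cup\omega)+3\kappa I(\omega,S)\le\lambda N_O(S)+\lambda N_{O\vee S}(\omega).
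\end{equation}
To see this, consider a cell $Q$. If $Q$ meets $S$, it contributes nothing to $N_O(S\cup\omega)-N_O(S)$, and at most $\lambda\one\{\omega\cap Q^+\ne\emptyset\}$ to $3\kappa I(\omega,S)$. If $Q$ misses $S$, it contributes nothing to $I(\omega,S)$, and it contributes to the difference only if $Q$ meets $O$ and $Q^+$ meets $\omega$.

For a concatenation of two walks, \eqref{closed} yields
\begin{equation}\label{cut}
W_z^O(\omega_1\circ\omega_2)\le W_z^O(\omega_1)\,W_z^{O\vee\omega_1}(\omega_2).
\end{equation}

In the next two statements, $\Lambda$ is a finite cube made of cells, and all walks and obstacles lie in $\Lambda$. We write $G^\Lambda_z(x,y)=\sum_{\omega:x\to y}W_z(\omega)$. No constant depends on $\Lambda$.

\begin{lemma}\label{lem:obstacle}
There is a constant $L_1$ with the following property. Let $z\ge z_0$ and $0\le p\le2$, and suppose that $L_1\kappa\Gamma\le1$, where
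\[
\Gamma=\max_{O,x,y}\sum_{\omega:x\to y}(1+|\omega|)^p\,W_z^O(\omega).
\]
Let $\theta:\mathbb N_0\to(0,\infty)$ satisfy $\theta(n)\le(1+|n-n'|)^p\theta(n')$ for all $n,n'$. Then, for all $O,x,y$,
\begin{equation}\label{obstacle}
\sum_{\omega:x\to y}\theta(|\omega|)W^O_z(\omega)\le e^{L\kappa}\sum_{\omega:x\to y}\theta(|\omega|)W_z(\omega).
\end{equation}
\end{lemma}

\begin{proof}
Since $\Gamma\ge1$, we may assume that $\lambda\le1$. At most $2\cdot5^d$ obstacles lie in a cell $Q$ for which $Q^{++}$ contains $x$ or $y$. Deleting them costs at most a factor $e^{L\kappa}$, so assume that there are none. It now suffices to show that deleting any one obstacle does not decrease the left side of \eqref{obstacle}.

Fix $o\in O$ with cell $Q$, and put $O'=O\setminus\{o\}$. Give each walk from $x$ to $y$ the mass $\theta(|\omega|)W_z^{O'}(\omega)$. Let $X$ be the total mass of the walks meeting $Q^+$, and $Y$ that of the walks through $o$. Restoring $o$ changes the total by at most $(e^\lambda-1)X-Y$. So it is enough to prove that
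\begin{equation}\label{harnack}
X\le L\Gamma Y.
\end{equation}

Let $T=Q^{++}\cap\Lambda$. We first check that the graph $T\setminus O'$ is $2$-connected. Remove one more vertex from it. Each cell is a $d$-connected grid and has lost at most two vertices, so it stays connected. Two cells sharing a face are joined by $(\rho+1)^{d-1}\ge4$ disjoint edges, of which at most three are lost. Thus the remaining graph is connected.

Take a walk $\omega$ contributing to $X$, and let $u$ and $w$ be its first and last vertices in $T$. Each has a neighbour outside $Q^{++}$, so neither lies in $Q^+$. Since $\omega$ meets $Q^+$, the points $u,w,o$ are distinct. By Menger's theorem there is a self-avoiding path $\zeta$ in $T\setminus O'$ from $u$ to $w$ through $o$. Fix one for each pair $(u,w)$. Write
\[
\omega=\omega_1\circ\xi\circ\omega_2,\qquad \omega'=\omega_1\circ\zeta\circ\omega_2,
\]
where $\xi$ is the part of $\omega$ from $u$ to $w$. Then $\omega'$ is self-avoiding and contributes to $Y$. It determines $(\omega_1,\omega_2)$, through its first and last visits to $T$.

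Put $S=\omega_1\cup\omega_2$, and let
\[
V=z^{|\omega_1|+|\omega_2|}\exp\Big(\sum_{\{x',y'\}\subset S}v(x'-y')+\lambda N_{O'}(S)\Big),
\]
where the sum is over pairs of distinct points. Since $z\ge z_0$ and $|\zeta|\le L$, we have $V\le LW_z^{O'}(\omega')$. By \eqref{closed},
\[
W_z^{O'}(\omega)\le LV\,W_z^{O'\vee S}(\xi).
\]
Also $\theta(|\omega|)\le L(1+|\xi|)^p\theta(|\omega'|)$. Summing over $\xi$ with $(\omega_1,\omega_2)$ fixed gives at most $L\Gamma\,\theta(|\omega'|)W_z^{O'}(\omega')$. Summing over $(\omega_1,\omega_2)$ gives \eqref{harnack}.
\end{proof}

\begin{proposition}\label{prop:rep}
Let $\kappa$ be small and $z\ge z_0$. If $G_z^\Lambda(x,y)\le2$ for all $x,y$, then for all $O,x,y$,
\begin{equation}\label{rep}
\sum_{\omega:x\to y}W_z^O(\omega)\le e^{L\kappa}G_z^\Lambda(x,y).
\end{equation}
The same statement holds with $\Lambda=\Z^d$.
\end{proposition}

\begin{proof}
Let $\Gamma(z')$ be the quantity in Lemma \ref{lem:obstacle}, with $p=0$ and parameter $z'\in[z_0,z]$. It is the maximum of finitely many polynomials, and hence continuous. For small $\kappa$,
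\[
\Gamma(z_0)\le e^{L\kappa}\sum_n(2dz_0e^{L\kappa})^n\le3.
\]
If $\Gamma(z')\le4$, the lemma with $\theta=1$ gives $\Gamma(z')\le2e^{L\kappa}\le3$. By continuity $\Gamma(z)\le3$, and the lemma gives \eqref{rep}. The last assertion follows from Fatou's lemma as $\Lambda\uparrow\Z^d$.
\end{proof}

\subsection{Bounds on the lace functions}

Fix $\Theta\ge\Theta_0$; in this subsection $L$ may also depend on $\Theta$. Call $(v,z)$ \emph{good} if $z_0\le z<z_c(v)$ and
\begin{equation}\label{good}
\|H_z\|_2^2\le B_1,\qquad \sup_k|k|^2|\hat G_z(k)|\le\Theta,\qquad \sup_x|x|^2G_z(x)\le\Theta.
\end{equation}
A good pair has $G_z\le1$, so Proposition \ref{prop:rep} applies to it. We often drop the subscript $z$.

For $M\ge1$ put $T_M=z^MC_M^0*G$. For small $\kappa$ and any obstacle set $O$, sums over walks from $0$ to $y$ satisfy
\begin{align}
\sum W^O&\le e^{L\kappa}G(y), & \sum|\omega|\,W^O&\le L\,(G*G)(y),\label{lines}\\
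\sum_{|\omega|\ge M}W^O&\le Le^{L\kappa M}T_M(y), & \sum_{|\omega|\ge2M}|\omega|\,W^O&\le Le^{L\kappa M}(T_M*G)(y).\label{tails}
\end{align}
The first bound is \eqref{rep}. For the second, cut at each possible time, use \eqref{cut}, and apply \eqref{rep} to the later part and then to the earlier one. For the third, cut at time $M$, and bound the weight of the initial self-avoiding part by $e^{L\kappa M}z^M$. For the fourth, cut in addition at each time in $[M,|\omega|]$; there are at least $|\omega|/2$ such times.

The next lemma is the usual diagram estimate, with smeared vertices.

\begin{lemma}\label{lem:diagram}
Let $N\ge2$, and let $h,f_1,\dots,f_{2N-1}$ be nonnegative functions on $\Z^d$. With $y_0=y_{2N}=0$, we have for every $j$
\[
\sum_{y_1,\dots,y_{2N-1}}\ \prod_{l=1}^{2N-1}f_l(y_l)\prod_{i=1}^Nh(y_{2i-2}+y_{2i-1}+y_{2i})\le\|h\|_1^N\,\|f_j\|_\infty\prod_{l\ne j}\|f_l\|_2.
\]
\end{lemma}

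\begin{proof}
Fix the $N$ arguments of $h$. The solutions are parametrised bijectively by the $N-1$ variables of even index. They are also parametrised by any $N-1$ of the variables of odd index, and by the even variables with one $y_{2i}$ replaced by $y_{2i-1}$. So the variables other than $y_j$ split into two parametrising families. Bound $f_j$ by its supremum, apply the Cauchy--Schwarz inequality to the two families, and sum over the arguments of $h$.
\end{proof}

\begin{proposition}\label{prop:lace}\leavevmode
\begin{enumerate}
\item[a)] If $\kappa$ is small and $(v,z)$ is good, then $\sum_{m,x}(m+|x|^2)z^m\overline\Pi_m(x)\le L$.
\item[b)] If the pairs $(v_i,z_i)$ are good, $\kappa_i\to0$ and $z_i\to z_*$, then $\|\bP^{v_i,z_i}-\bP^{0,z_*}\|\to0$.
\end{enumerate}
\end{proposition}

\begin{proof}
a) Take absolute values in \eqref{lace}. We have $|U_{st}|\le h(\gamma_t-\gamma_s)$, where $h=\delta_0+L\kappa\one\{|x|_\infty\le\rho\}$, and $\|h\|_1\le e^{L\kappa}$.

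Let $N\ge2$. The times $s_i,t_i$ cut the walk into $2N-1$ pieces, with lengths $m_j$ and displacements $y_j$. Only the $N-2$ pieces with $j=3,5,\dots,2N-3$ can have length zero. The lace pairs give the factors $h$ of Lemma \ref{lem:diagram}.

By \eqref{compat}, all pairs within one piece are compatible, so each piece carries its own weight $W$. Moreover, all interior times of a piece are compatible with the same interval of earlier times. This interval is contained in the three preceding pieces. Let $S$ be the set of sites visited during it. Each is visited at most three times, since the pieces are self-avoiding. The interaction of the piece $\omega$ with earlier times is therefore at most
\[
e^{L\kappa}\,\one\{\omega^\circ\cap S=\emptyset\}\,e^{3\kappa I(\omega,S)},
\]
where the first factor accounts for its last vertex. By \eqref{closed}, the piece contributes at most $e^{L\kappa}W^{\emptyset\vee S}(\omega)$.

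Fix all the $y_j$, and sum over the pieces from the last to the first. The bounds \eqref{lines} and \eqref{tails} are uniform in the obstacles, so the sums factorise. Each piece gives $e^{L\kappa}G$, or $e^{L\kappa}H$ if its length must be positive.

Now use $m+|x|^2\le2N\sum_j(m_j+|y_j|^2)$. The piece carrying the weight $m_j+|y_j|^2$ gives $L(G*G+|y|^2G)$, which is bounded by $L$ in supremum norm. By Lemma \ref{lem:diagram}, the laces with $N$ pairs contribute at most
\begin{equation}\label{geom}
LN^2\Big(e^{L\kappa}\sqrt{B_1(1+B_1)}\Big)^N.
\end{equation}
The constant in $e^{L\kappa}$ does not depend on $\Theta$, and \eqref{geom} is summable for small $\kappa$.

For $N=1$, the pairs within $[1,m]$ give the weight of the walk after its first step, and the pairs $0t$ with $t<m$ give at most $e^{L\kappa}$. The contribution to $z^m\overline\Pi_m(x)$ is thus at most $Lh(x)\sum_{|e|=1}z^{m-1}C_{m-1}(x-e)$. Since $h$ has bounded support, \eqref{lines} completes the proof of a).

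b) Each $P_m^{v_i,z_i}(x)$ converges to $P_m^{0,z_*}(x)$. So it suffices to show that the part $m>M'$ of the sum in a) tends to zero, as $i\to\infty$ and then $M'\to\infty$. By \eqref{geom} we may fix $N$.

Let $N\ge2$, fix $M$, and consider the term with weight $m_j+|y_j|^2$. If some other piece has length at least $M$, apply the first bound of \eqref{tails} to that piece, in $\ell^2$. Otherwise $|y_j|\le2M+\rho\sqrt d$, because $y_j$ shares a factor $h$ with at most two other displacements. In this case $m_j\ge m-2NM$, which exceeds both $2M$ and $|y_j|^2$ once $m>M'(N,M)$. We then apply the second bound of \eqref{tails} to piece $j$, and use $\|T_M*G\|_\infty\le L\|T_M\|_2$. Altogether the part $m>M'$ is at most
\[
L_N\,e^{L\kappa M}\|T_M\|_2,
\]
with $L_N$ independent of $M$. The second bound of \eqref{tails} gives the same estimate for $N=1$.

Finally, $z_*\le1/\mu$. So \eqref{good} and Parseval's identity give
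\[
\limsup_{i\to\infty}\|T_M\|_2^2\le\Theta^2\int|\mu^{-M}\hat C^0_M(k)|^2\,|k|^{-4}\,dk.
\]
The functions $\mu^{-M}\hat C_M^0$ are uniformly bounded by Theorem \ref{thm:HS}. They tend to zero in $L^2$, because $\sum_M\|\mu^{-M}C_M^0\|_2^2\le1+B_0$. As $|k|^{-4}$ is integrable, the right side tends to zero as $M\to\infty$.
\end{proof}

\subsection{Checking Condition \ref{cond}}

Let $\bP^0=\bP^{0,1/\mu}$. Proposition \ref{prop:lace} a), with $v=0$ and $\Theta=\Theta_0$, gives $\|\bP^0\|<\infty$ by monotone convergence. For a good pair with small $\kappa$, equation \eqref{conv} gives
\begin{equation}\label{F}
\hat G_z(k)F(k)=1,\qquad F(k)=1-\sum_m\hat P_m^{v,z}(k).
\end{equation}
The function $F$ is real and continuous, and $F(0)=1/\chi(z)$. Since $F$ has no zero, it is positive. In particular, letting $z\uparrow1/\mu$ with $v=0$ shows that $\bP^0$ satisfies P2. By Theorem \ref{thm:HS}, it satisfies all the hypotheses of Theorem \ref{thm:conv}.

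\begin{proposition}\label{prop:boot}
There is a $\Theta=\Theta(d)$ such that, for small $\kappa$, the pair $(v,z)$ is good for every $z\in[z_0,z_c)$.
\end{proposition}

\begin{proof}
We first show that, for a suitable $\Theta$ and small $\kappa$, a good pair satisfies all three inequalities in \eqref{good} strictly. If not, there are good pairs $(v_i,z_i)$, with $\kappa_i\to0$ and $z_i\to z_*$, for which one of them is an equality. Let $F_i$ be the corresponding functions in \eqref{F}, and let $F_*$ be the one built from $\bP^{0,z_*}$. Theorem \ref{thm:HS} gives $F_*(k)\ge|k|^2/\Theta_0$. We claim that for large $i$,
\begin{equation}\label{IR}
F_i(k)\ge\frac{|k|^2}{2\Theta_0}\qquad\text{for all }k.
\end{equation}
If $z_*<1/\mu$, then $F_*\ge1/\chi^0(z_*)>0$, and $F_i\to F_*$ uniformly by Proposition \ref{prop:lace} b). This gives \eqref{IR}. If $z_*=1/\mu$, then $F_*(0)=0$, and by symmetry
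\[
F_i(k)\ge F_i(k)-F_i(0)\ge F_*(k)-\tfrac12|k|^2\,\|\bP^{v_i,z_i}-\bP^{0,z_*}\|.
\]
This gives \eqref{IR} again.

For large $i$ we also have $\|\bP^{v_i,z_i}\|\le\|\bP^0\|+1=:R$. Hence $|\nabla^2F_i|\le R$ and, by symmetry, $|\nabla F_i(k)|\le R|k|$. Together with \eqref{IR}, this gives
\[
\sup_x|x|^2G_{z_i}(x)\le\int\Big(\frac{|\nabla^2F_i|}{F_i^2}+\frac{2|\nabla F_i|^2}{F_i^3}\Big)dk\le\Theta_1,
\]
where $\Theta_1$ depends only on $d$, $\Theta_0$ and $R$. Choose $\Theta>\max(2\Theta_0,\Theta_1)$. Then the last two inequalities in \eqref{good} are strict for large $i$. By \eqref{IR} and dominated convergence,
\[
\|H_{z_i}\|_2^2=\int F_i^{-2}\,dk-1\ \longrightarrow\ \int F_*^{-2}\,dk-1=\|H^0_{z_*}\|_2^2\le B_0<B_1.
\]
This is a contradiction.

Since $z_0^nc_n\le(e^{L\kappa}/2)^n$, the three quantities in \eqref{good} at $z=z_0$ converge to their values for $v=0$ as $\kappa\to0$. So $(v,z_0)$ is good for small $\kappa$. The three quantities are continuous on $[z_0,z_c)$, and the proposition follows.
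\end{proof}

From now on $\Theta$ has this value. By monotone convergence, Proposition \ref{prop:lace} a) also holds at $z_c$. So do the bounds $G_{z_c}\le1$ and, for almost every $k$, $|\hat G_{z_c}(k)|\le\Theta|k|^{-2}$.

Without submultiplicativity, it is not automatic that $\chi$ diverges at $z_c$. Collapsed configurations could conceivably determine $z_c$ while $\chi$ is still finite. We rule this out next.

\begin{proposition}\label{prop:div}
For small $\kappa$, we have $\chi(z_c)=\infty$.
\end{proposition}

\begin{proof}
Suppose that $\chi_*=\chi(z_c)<\infty$, and work in a finite cube $\Lambda$ made of cells. Put $g_x(z)=\sum_yG_z^\Lambda(x,y)$. Let $z'>z_c$ be the first value at which $g_x(z')=g_x(z_c)+1$ for some $x$. On $[z_c,z']$ we have $G^\Lambda_z\le2$ and $g_x\le\chi_*+1$. There, \eqref{cut} and \eqref{rep} give
\[
z\,g_x'(z)\le L\sum_wG_z^\Lambda(x,w)g_w(z)\le L(\chi_*+1)^2.
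\]
Hence $z'-z_c\ge\varepsilon$ for some $\varepsilon>0$ independent of $\Lambda$. Letting $\Lambda\uparrow\Z^d$ gives $\chi(z_c+\varepsilon)\le\chi_*+1$, which contradicts the definition of $z_c$.
\end{proof}

Letting $z\uparrow z_c$ in \eqref{F} at $k=0$, we conclude that $\bP^{v,z_c}$ satisfies P2, and hence Condition \ref{cond}. Moreover,
\begin{equation}\label{close}
\|\bP^{v,z_c(v)}-\bP^0\|\to0\qquad\text{as }\kappa\to0.
\end{equation}
Indeed, given $v_i$ with $\kappa_i\to0$, choose $z_i\in(z_c(v_i)-1/i,\,z_c(v_i))$ such that $\|\bP^{v_i,z_i}-\bP^{v_i,z_c(v_i)}\|\le1/i$. Then $z_i\to1/\mu$, and Proposition \ref{prop:lace} b) applies.

\subsection{Proof of Theorem \ref{thm:saw}}

By \eqref{close}, Theorem \ref{thm:conv} applies to $A_n=z_c^nC_n$ for small $\kappa$. This proves a) and b), with $\mu_v=1/z_c$. It also gives the central limit theorem for $\gamma_n$, and the bound $a_n\le L$ uniformly in $v$. It remains to prove c).

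\medskip\noindent\textbf{Finite-dimensional distributions.}
Let $0=n_0<n_1<\dots<n_r$ depend on $n$, with $n_j/n\to u_j$ and $0=u_0<u_1<\dots<u_r$. We show by induction on $r$ that, for $k_1,\dots,k_r\in\mathbb R^d$,
\begin{equation}\label{fdd}
z_c^{n_r}\sum_{\gamma\in\Omega_{n_r}}K[0,n_r]\prod_{j=1}^re^{ik_j\cdot(\gamma_{n_j}-\gamma_{n_{j-1}})/\sqrt n}\ \longrightarrow\ \alpha\prod_{j=1}^re^{-\sigma^2(u_j-u_{j-1})|k_j|^2/2}.
\end{equation}
The case $r=1$ is the central limit theorem. For $r\ge2$, insert \eqref{KJK} with $t=n_{r-1}$. A term with $b-a=m$ is at most $Lz_c^m\sum_x\overline\Pi_m(x)$ in absolute value, and there are at most $m-1$ such terms. By Proposition \ref{prop:lace} a), we may pass to the limit with $t-a$ and $b-t$ fixed.

The phase contributed by $[a,b]$ then tends to $1$ uniformly, and the sums over $[0,a]$, $[a,b]$ and $[b,n_r]$ factorise. The induction hypothesis applies to the first, and the case $r=1$ to the last. So the limit is the product of Gaussians in \eqref{fdd}, times a constant independent of the $k_j$. Setting all $k_j=0$ shows that this constant is $\alpha$.

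\medskip\noindent\textbf{Tightness.}
We need a version of \eqref{rep} for walks of fixed length, and we obtain it from Lemma \ref{lem:obstacle} with $p=9/8$.

First we bound $\Gamma$. Let $M\ge2$ and $z'=z_ce^{-1/M}$, so that $z'\ge z_0$. Since $a_n\le L$, we have $\chi(z')\le LM$, and therefore $|\hat G_{z'}(k)|\le L\min(M,|k|^{-2})$. Cut a walk of length at least $2M$ at one time in $[1,M]$ and one in $[M,|\omega|]$. There are at least $M|\omega|/2$ choices. On the first part, $W^O_{z_c}\le eW^O_{z'}$. So \eqref{cut} and \eqref{rep} give
\begin{align*}
\sum_{\omega:x\to y,\ |\omega|\ge2M}|\omega|\,W_{z_c}^O(\omega)&\le\frac LM\,\|G_{z'}*G_{z_c}*G_{z_c}\|_\infty\\
&\le\frac LM\int\min(M,|k|^{-2})\,|k|^{-4}\,dk\le LM^{-1/4}.
\end{align*}
The last step uses $\min(M,|k|^{-2})\le M^{3/4}|k|^{-1/2}$ and $d\ge5$. Summing over dyadic $M$, we get $\Gamma\le L$ for $p=9/8$, all $z\in[z_0,z_c]$ and all $\Lambda$. Hence Lemma \ref{lem:obstacle} applies for small $\kappa$, and \eqref{obstacle} extends to $\Z^d$ by Fatou's lemma.

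For $r\ge2$, use \eqref{obstacle} with $z=z_ce^{-1/r}$ and $\theta(n)=(1+|n-r|)^{-9/8}$. This gives
\[
\sum_{\omega:x\to y,\ |\omega|=r}W^O_{z_c}(\omega)\le L\sum_{n\ge0}(1+|n-r|)^{-9/8}e^{-n/r}A_n(y-x).
\]
Sum over $y$, with and without the weight $|y-x|^2$, and use Theorem \ref{thm:conv} a) and b). With a constant $C_v$ independent of $O$, $x$ and $r$, we obtain
\begin{equation}\label{fixed}
\sum_{\omega_0=x,\ |\omega|=r}W_{z_c}^O(\omega)\le C_v,\qquad \sum_{\omega_0=x,\ |\omega|=r}|\omega_r-\omega_0|^2\,W_{z_c}^O(\omega)\le C_vr.
\end{equation}
These bounds are trivial for $r\le1$.

Now let $0\le s\le t\le u\le n$ be integers. Cut $\gamma$ at $s$, $t$ and $u$ using \eqref{cut}, and apply \eqref{fixed} to the four parts, starting with the last. Since $\inf_na_n>0$, we get
\[
\mathbb E_n\big[|\gamma_t-\gamma_s|^2\,|\gamma_u-\gamma_t|^2\big]\le C_v'\,(t-s)(u-t).
\]
For $X(t)=\gamma_{\lfloor nt\rfloor}/\sqrt n$ and real $0\le s\le t\le u\le1$, it follows that
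\[
\mathbb E_n\big[|X(t)-X(s)|^2\,|X(u)-X(t)|^2\big]\le4C_v'(u-s)^2,
\]
because the left side vanishes when $u-s<1/n$. This is the moment criterion of \cite[Theorem 13.5]{Bi}. Together with \eqref{fdd}, it proves c). \qed

\begin{thebibliography}{99}
\bibitem{ABR} L. Avena, E. Bolthausen and C. Ritzmann, A local CLT for convolution equations with an application to weakly self-avoiding random walks, arXiv:1301.6071.
\bibitem{BSW} R. Bauerschmidt, G. Slade and B. C. Wallace, Four-dimensional weakly self-avoiding walk with contact self-attraction, \emph{J. Stat. Phys.} 167 (2017).
\bibitem{Bi} P. Billingsley, \emph{Convergence of Probability Measures}, 2nd ed., Wiley, 1999.
\bibitem{BS} D. Brydges and T. Spencer, Self-avoiding walk in 5 or more dimensions, \emph{Comm. Math. Phys.} 97 (1985).
\bibitem{HH} A. Hammond and T. Helmuth, Self-attracting self-avoiding walk, \emph{Probab. Theory Related Fields} 175 (2019).
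\bibitem{HS1} T. Hara and G. Slade, Self-avoiding walk in five or more dimensions. I. The critical behaviour, \emph{Comm. Math. Phys.} 147 (1992).
\bibitem{HS2} T. Hara and G. Slade, The lace expansion for self-avoiding walk in five or more dimensions, \emph{Rev. Math. Phys.} 4 (1992).
\bibitem{dH} F. den Hollander, \emph{Random Polymers}, Lecture Notes in Mathematics 1974, Springer, 2009.
\bibitem{Ke} H. Kesten, On the number of self-avoiding walks, \emph{J. Math. Phys.} 4 (1963).
\bibitem{Liu} Y. Liu, A general approach to massive upper bound for two-point function with application to self-avoiding walk torus plateau, arXiv:2310.17321.
\bibitem{MS} N. Madras and G. Slade, \emph{The Self-Avoiding Walk}, Birkh\"auser, 1993.
\bibitem{Sl} G. Slade, The diffusion of self-avoiding random walk in high dimensions, \emph{Comm. Math. Phys.} 110 (1987).
\bibitem{Ue} D. Ueltschi, A self-avoiding walk with attractive interactions, \emph{Probab. Theory Related Fields} 124 (2002).
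\end{thebibliography}

\end{document}
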